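# Recurrence of the critical point and the Hausdorff dimension of subsets of the boundary of the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Jarník–Besicovitch theorem for the Mandelbrot set $M$: the summable parameters whose critical point is recurrent with exponent $\sigma\in[0,1]$ form a set of Hausdorff dimension $2/(1+\sigma)$. We also show that the dimension of any set of Collet–Eckmann parameters is bounded by the dimensions of their Julia sets. Hence the Collet–Eckmann part of $\partial M$, which has dimension two, is a countable union of sets of smaller dimension.

## Introduction

Let $P_c(z)=z^2+c$, with Julia set $J_c$. Shishikura [S] proved that $\operatorname{H-dim}\partial M=2$ by transferring large hyperbolic subsets of Julia sets to the parameter plane. The parameters he obtains have non-recurrent critical point, and the transfer gives only a lower bound. We ask how the dimension is distributed among the rates of recurrence, and whether the transfer can be reversed.

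Put $c_n=P_c^n(0)$ and $D_n=D_n(c)=|(P_c^{n-1})'(c)|$. Let $\mathcal S$ be the set of *summable* parameters, that is, of $c\in M$ with $\sum 1/D_n<\infty$. Let $\mathcal{CE}\subset\mathcal S$ be the set of *Collet–Eckmann* parameters, for which $D_n$ grows exponentially. Both lie in $\partial M$. The *recurrence exponent* of $c\in\mathcal S$ is
$$\sigma(c)=\limsup_{n\to\infty}\frac{\log(1/|c_n|)}{\log D_n}\in[0,1].$$

**Theorem A.** *For $0\le\sigma\le1$ and every open set $U$ meeting $\partial M$,*
$$\operatorname{H-dim}\{c\in\mathcal S\cap U\mid\sigma(c)=\sigma\}=\operatorname{H-dim}\{c\in\mathcal S\mid\sigma(c)\ge\sigma\}=\frac2{1+\sigma}.$$
*If $\sigma<1$, the same holds with $\mathcal{CE}$ in place of $\mathcal S$.*

**Theorem B.** *For every non-empty $E\subset\mathcal{CE}$,*
$$\operatorname{H-dim}E\le\sup_{c\in E}\frac{\operatorname{H-dim}J_c}{1+\sigma(c)}.$$

**Theorem C.** *For $0\le\sigma<1$, the set $\{c\in\mathcal{CE}\mid\sigma(c)\ge\sigma\}$ is a countable union of sets of dimension less than $2/(1+\sigma)$. In particular, $\mathcal{CE}$ has zero Hausdorff measure for every gauge $h$ with $\log h(r)/\log r\to2$ as $r\to0$, such as $r^2(\log 1/r)^A$.*

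The case $\sigma=0$ of Theorem A is Shishikura's theorem, and his hyperbolic sets are an input for all our lower bounds. Theorem B is a converse to [S, Theorem 1].

The model for Theorem A is the theorem of Jarník and Besicovitch on well approximable numbers. Dynamical versions are due to Hill and Velani [HV], for a fixed expanding rational map, and to Aspenberg and Persson [AP], for families of interval maps. In our problem the target is the critical point itself. Each close approach destroys part of the accumulated expansion and forces the orbit to repeat its past. We handle this by a recursion on closest returns.

Theorem B also uses a one-sided similarity between $M$ and $J_c$. Similarity theorems were proved by Tan Lei [T] at Misiurewicz parameters, by Rivera-Letelier [R1] at semi-hyperbolic ones, and by Graczyk and Świątek [GSw] at parameters typical for harmonic measure. For the Lebesgue density of $\mathbb C\setminus M$ at Collet–Eckmann parameters, see [ABC].

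These results fall short of the conjecture, recorded in [S], that $\partial M$ has area zero. They are much finer than a statement about area, but our arguments give no information outside $\mathcal S$.

In §1 we state the upper and lower estimates and deduce Theorems A–C. Sections 2 and 3 prepare the upper estimate, which is proved in §4. The lower estimate is proved in §5.

## §1. Notation and the two main estimates

We write $B(z,r)$ for an open disc and $\xi_n(\lambda)=P_\lambda^n(0)$. The chain rule gives
$$D_{n+1}=2|c_n|D_n,\qquad \xi_n'(\lambda)=b_n(\lambda)\,(P_\lambda^{n-1})'(\lambda),\qquad b_n(\lambda)=\sum_{k=0}^{n-1}\frac1{(P_\lambda^k)'(\lambda)}.\tag{1.1}$$
The first identity explains why $\sigma(c)\le1$ on $\mathcal S$. A time $n\ge1$ is a *record* for $c$ if $|c_n|<|c_j|$ for $1\le j<n$. The signs $\lesssim$ and $\asymp$ denote inequality and equality up to a bounded factor.

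**Theorem 1.** *Let $E\subset\mathcal S$, with $\sigma(c)\ge\sigma\ge0$ on $E$. Suppose either that $s=2$, or that $E\subset\mathcal{CE}$ and $\operatorname{H-dim}J_c<s\le2$ for all $c\in E$. Then $\operatorname{H-dim}E\le s/(1+\sigma)$.*

**Theorem 2.** *Let $U$ be an open set meeting $\partial M$, let $0\le\sigma\le1$, and let $0<s'<2/(1+\sigma)$. There is a Cantor set $Y\subset\mathcal S\cap U$ with $\operatorname{H-dim}Y\ge s'$ on which $\sigma(c)=\sigma$. If $\sigma<1$, then $Y\subset\mathcal{CE}$.*

**Proof of Theorem A.** Combine Theorem 2 with the case $s=2$ of Theorem 1. ∎

**Proof of Theorem B.** Let $t$ exceed the supremum. For $c\in E$ we have $\operatorname{H-dim}J_c<2$ by (2.4) below. So there are rationals $s\in(\operatorname{H-dim}J_c,2]$ and $\sigma\in[0,\sigma(c)]$ with $s/(1+\sigma)<t$. Apply Theorem 1 to the countably many resulting subsets of $E$. ∎

**Proof of Theorem C.** By (2.4), $\mathcal{CE}$ is the union of its subsets on which $\operatorname{H-dim}J_c\le2-1/k$. Apply Theorem B to each. A set of dimension less than two is null for all the stated gauges. ∎

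## §2. Derivatives along orbits

Fix $c\in\mathcal S$ and put $f=P_c$. Constants in this section may depend on $c$. We use the following known results.

**(2.1) Transversality** ([L], [A]). The limit $\beta(c)=\lim b_n(c)$ is non-zero. In particular $\xi_n'(c)\to\infty$, so $c\in\partial M$.

**(2.2) Expansion away from $0$** ([GS2]; see also [RS, §2.1]). The filled Julia set equals $J_c$, and $f$ is uniformly expanding on the set of points of $J_c$ whose orbits avoid a given neighborhood of $0$. By compactness, for each $y>0$ there is then $a>0$ such that $|(f^m)'(z)|\ge a$ whenever $y\le|f^j(z)|\le4$ for $0\le j<m$.

**(2.3) Backward contraction** ([R2, Theorem A]). For each $K>1$ and all sufficiently small $y$, every component of $f^{-m}(B(0,Ky))$, $m\ge0$, that meets $\overline B(c,y^2)$ has diameter at most $2y^2$. (The factor $2$ allows for the change from the spherical metric.)

**(2.4) Regularity** ([RS], [LS]). The dimension $\delta=\operatorname{H-dim}J_c$ is less than $2$. There is a measure $\mu$ on $J_c$ such that, for each $\varepsilon>0$ and all small $r$,
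$$r^{\delta+\varepsilon}\le\mu(B(z,r))\le r^{\delta-\varepsilon}\qquad(z\in J_c).$$

**(2.5) Hölder property** ([GS1]). If $c\in\mathcal{CE}$, the basin of infinity is a Hölder domain. Thus a point at distance at least $d\le1/2$ from $J_c$ leaves $\overline B(0,4)$ in $O(\log1/d)$ steps.

The first two lemmas are standard consequences of backward contraction.

**Lemma 2.1.** *For $K\ge4$ there is $y_0=y_0(c,K)>0$ with the following property. Let $0<y\le y_0$, and let $z_0,\dots,z_m$ be an orbit with $|z_j|\ge y$ for $j<m$ and $|z_m|<Ky$.*

*(i) The branch of $f^{-m}$ sending $z_m$ to $z_0$ is defined on $B(0,Ky)$.*

*(ii) If also $|z_m|\le y$ and $|z_0-c|\le y^2$, then $|(f^m)'(z_0)|\ge(K-1)/(2y)$.*

*Proof.* Let $W_j$ be the component of $f^{-(m-j)}(B(0,Ky))$ containing $z_j$. If $0\in W_j$ for some $j<m$, then $W_{j+1}$ contains $c$ and $z_{j+1}$, so its diameter is at least $y^2$. But (2.3), applied with $2K$ and $y/2$, bounds it by $y^2/2$. This proves (i).

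In (ii), (2.3) gives $\operatorname{diam}W_0\le2y^2$. Apply Schwarz' lemma to the inverse branch on $B(z_m,(K-1)y)$. ∎

**Lemma 2.2.** *There is $a>0$ such that the following hold for every orbit $z_0,\dots,z_m$, $m\ge1$, of non-zero points with $|z_j|\le4$ for $j<m$.*

*(i) If $|z_m|=\min_j|z_j|$, then $|(f^m)'(z_0)|\ge a$. If moreover $|z_0|\le y_0(c,K)$, then $|(f^m)'(z_0)|\ge K-1$.*

*(ii) If $|z_0|=\min_j|z_j|$ and $|z_m|\le y_0(c,4)$, then $|(f^m)'(z_1)|\ge1$.*

*(iii) In all cases, $|(f^m)'(z_0)|\ge a\min_{j<m}|z_j|$.*

*Proof.* (i) Mark the times $i$ at which $|z_i|\le y_0$ and $|z_i|\le|z_j|$ for all $j<i$. For consecutive marked times $i<k$, apply Lemma 2.1(ii) to $z_{i+1},\dots,z_k$ with $y=|z_i|$. It gives $|(f^{k-i})'(z_i)|\ge K-1$. If any time is marked, then $m$ is. The part of the orbit before the first marked time is covered by (2.2). Take $K=4$ to define $a$.

(ii) Now mark the times $i$ with $|z_i|\le|z_j|$ for all $j>i$. These include $0$ and $m$. For consecutive marked times $i<k$, Lemma 2.1(ii) with $y=|z_k|$ gives $|(f^{k-i})'(z_{i+1})|\ge3$.

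(iii) By (2.2) we may assume that there is a last time $k<m$ with $|z_k|\le y_0(c,4)$. Let $i\le k$ minimize $|z_i|$. Use (i) up to time $i$, then $|f'(z_i)|=2|z_i|$, then (ii) for $z_i,\dots,z_k$, and finally (2.2). Decrease $a$ as needed. ∎

The next lemma is a version of the bound period estimate of [BC], with the distortion sum of [Ts].

**Lemma 2.3.** *If $c\in\mathcal{CE}$, there is $\kappa>0$ such that:*

*(i) For all small $R$, some $f^n$ is univalent on $B(c,R)$ and satisfies $|(f^n)'(c)|\ge R^{-1/2-\kappa}$.*

*(ii) If $n'<n$ are consecutive records and $|c_{n'}|$ is small, then $D_n\ge D_{n'}|c_{n'}|^{-\kappa}$.*

*Proof.* Since $D_k\le4^k$ and $D_k$ grows exponentially, $\sum D_k^\gamma/D_{k+1}<\infty$ for some $\gamma\in(0,1)$. By (1.1),
$$D_k\gtrsim|c_k|^{-1-\gamma}.\tag{2.6}$$

(i) Let $N$ be the first integer with $R\sum_{k=1}^ND_k/|c_k|>1/10$. Induction on $n<N$ shows that, on $B(c,R)$,
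$$\left|\frac{(f^n)'(z)}{(f^n)'(c)}-1\right|\le\exp\Big(\sum_{k=1}^n\frac{2RD_k}{|c_k|}\Big)-1<\frac12.$$
So these iterates are univalent there. Moreover,
$$\frac1{10R}<\sum_{k\le N}\frac{2D_k^2}{D_{k+1}}\lesssim\max_{k\le N}D_k^{2-\gamma},$$
which gives (i).

(ii) Put $x=|c_{n'}|$, $z=c_{n'+1}$ and $j=n-n'-1$, so that $D_n/D_{n'}=2x|(f^j)'(z)|$. Let $f^k$ be the iterate given by (i) for $R=2x^2$. By Koebe's theorem, $|(f^i)'(z)|\asymp|(f^i)'(c)|$ for $i\le k$.

If $k\le j$, Lemma 2.2(i) gives $|(f^j)'(z)|\gtrsim|(f^k)'(z)|\gtrsim x^{-1-2\kappa}$. If $k>j$, comparing $i=j$ with $i=j+1$ gives $|c_{j+1}|\asymp|c_n|\le x$. Then (2.6) gives $|(f^j)'(z)|\asymp D_{j+1}\gtrsim x^{-1-\gamma}$. In both cases (ii) follows after decreasing $\kappa$. ∎

## §3. From the dynamical plane to the parameter plane

**Lemma 3.1.** *There are absolute constants $\theta_0,C>0$ as follows. Suppose $f^n=P_c^n$ is univalent on $B(z,\rho)$ and $\sum_{k=0}^n|(f^k)'(z)|^{-1}\le S$. Let $t=\lambda-c$, and suppose $\theta:=(|w-z|+S|t|)/\rho\le\theta_0$. Then $P_\lambda^n(w)=f^n(y)$ for a point $y$ with*
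$$|y-z|\le2\theta\rho,\qquad\Big|y-w-t\sum_{k=1}^n\frac1{(f^k)'(z)}\Big|\le C\theta S|t|.$$

*Proof.* By Koebe's theorem, $(f^k)'=(1+O(\theta))(f^k)'(z)$ on $B(z,4\theta\rho)$ for $k\le n$. Put $y_0=w$, and suppose $|y_{k-1}-z|\le2\theta\rho$. Since $|t/(f^k)'(z)|\le\theta\rho$, we can solve $f^k(y_k)=f^k(y_{k-1})+t$ with
$$y_k-y_{k-1}=(1+O(\theta))\,t/(f^k)'(z).$$
Summing the increments gives $|y_k-z|\le2\theta\rho$, so the induction continues. By construction $P_\lambda^k(w)=f^k(y_k)$. Take $y=y_n$. ∎

**Corollary 3.2.** *Suppose $\sum_k1/D_k(c)\le S$, $|b_n(c)|\ge1/S$, and $f^{n-1}$ is univalent on $B(c,\rho)$. Then $|\xi_n'(\lambda)/\xi_n'(c)-1|\le1/2$ for $|\lambda-c|\le\varepsilon_S\rho$, where $\varepsilon_S>0$ depends only on $S$.*

*Proof.* Lemma 3.1, with $z=c$ and $w=\lambda$, gives $|\xi_n(\lambda)-\xi_n(c)|\lesssim\rho D_n$ for $|\lambda-c|\le\theta_0\rho/(2S)$. By Cauchy's estimate, $|\xi_n''|\lesssim S^2D_n/\rho$ on the concentric disc of half the radius. On the other hand, $|\xi_n'(c)|\ge D_n/S$ by (1.1). ∎

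**Proposition 3.3.** *Let $c\in\mathcal{CE}$. For every sufficiently small $\eta>0$ and all $\lambda\in M$ sufficiently close to $c$,*
$$\operatorname{dist}\big(c+\beta(c)(\lambda-c),\,J_c\big)\le|\lambda-c|^{1+\eta}.$$

*Proof.* Put $r=|\lambda-c|$ and $R=r^{1-2\eta}$, and take $n$ from Lemma 2.3(i). Since $4^n\ge R^{-1/2}$ and $b_n(c)$ converges exponentially, $|b_{n+1}(c)-\beta(c)|\lesssim r^{2\eta}$ if $\eta$ is small. By Lemma 3.1, the point $\zeta=P_\lambda^n(\lambda)$ equals $f^n(y)$, where
$$y=c+\beta(c)(\lambda-c)+O(r^{1+2\eta}).$$
Since $\lambda\in M$, the $P_\lambda$-orbit of $\zeta$ stays in $\overline B(0,2)$.

Suppose the assertion fails. Then $B(y,r^{1+\eta}/2)$ misses $J_c$. For small $\eta$, Koebe's theorem gives
$$d:=\operatorname{dist}(\zeta,J_c)\gtrsim r^{1+\eta}R^{-1/2-\kappa}\ge r^{(1-\kappa)/2}.$$
Let $N$ be the first time with $|f^N(\zeta)|>4$. By (2.5), $N\lesssim\log1/r$.

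There is a constant $b>0$ such that $f^N$ maps $B(\zeta,bd)$ univalently into $\{|z|>3\}$. Indeed, $f$ is a local isometry of the hyperbolic metric of $\mathbb C\setminus J_c$, so all images of this disc have hyperbolic diameter $O(b)$. For bounded $z$, the hyperbolic distance from $z$ to $-z$ is bounded below, as one sees in the Böttcher coordinate.

Let $i<N$ minimize $|f^i(\zeta)|$. By Lemma 2.2(i), $|(f^i)'(\zeta)|\gtrsim1$. Since $0\in J_c$, Koebe's theorem gives $|f^i(\zeta)|\gtrsim d$. Lemma 2.2(iii) now yields
$$\sum_{k=0}^N|(f^k)'(\zeta)|^{-1}\lesssim N/d.$$
So Lemma 3.1 applies with $z=w=\zeta$, $\rho=bd$ and $\theta\lesssim Nr/d^2\lesssim r^\kappa\log1/r$. It gives $|P_\lambda^N(\zeta)|>3$, a contradiction. ∎

**Lemma 3.4.** *Let $E\subset\mathcal{CE}$, with $\operatorname{H-dim}J_c<s$ on $E$, and let $\varepsilon>0$. Then $E$ is a countable union of sets $F$ with the following property. For $0<r\le R$ with $r\le1$, every subset of $F$ of diameter at most $R$ can be covered by $C_F(R/r)^sr^{-\varepsilon}$ sets of diameter at most $r$.*

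*Proof.* For $c\in E$, choose a rational $\eta<\varepsilon/2$ as in Proposition 3.3, and choose $s_1$ with $\operatorname{H-dim}J_c<s_1<s$. By (2.4), for small $R$ an $R^{1+\eta}$-separated subset of $J_c\cap B(c,2|\beta(c)|R)$ has at most $R^{-\eta s_1}$ points. By Proposition 3.3, for $R\le R_0(c)$ the set $M\cap\overline B(c,R)$ is therefore covered by $R^{-\eta s}$ sets of diameter at most $R^{1+\eta}$.

Take $R_0(c)$ rational, and let $F$ consist of the parameters with given $\eta$ and $R_0$. Cutting into boundedly many pieces, we may assume $R\le R_0$. Apply the covering repeatedly until the diameter bound $R_*$ satisfies $R_*^{1+\eta}<r\le R_*$. This produces at most $(R/R_*)^s$ sets. Each can be cut into $O((R_*/r)^2)=O(r^{-2\eta})$ pieces of diameter at most $r$. ∎

## §4. Counting closest returns

We prove Theorem 1. For $\sigma=0$ it is trivial when $s=2$, and otherwise follows from Lemma 3.4. So let $\sigma>0$, and fix $\tau\in(0,\sigma)$ and a small $\varepsilon>0$.

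### Step 0. Reduction to records and to uniform constants

Every $c\in E$ has infinitely many *records* $n$ with
$$|c_n|\le D_n^{-\tau}.\tag{4.1}$$
To see this, take any large $n$ satisfying (4.1), and let $n'\le n$ be the last record. Then $|c_{n'}|\le|c_n|$, and $D_{n'+1}\le D_{n+1}$ by Lemma 2.2(ii). Since (4.1) is equivalent to $|c_n|^{1-\tau}D_{n+1}^\tau\le2^\tau$, it holds for $n'$ as well. Finally, $n'\to\infty$ because $c_{n'}\to0$.

It suffices to treat each member $F$ of a countable decomposition of $E$. We may thus assume that, for an integer $S$ and all $c\in F$,
$$\sum_k1/D_k\le S,\qquad |b_n(c)|\ge1/S\quad(n\ge S).$$
Let $K\ge4S^2+1$ be a large constant, to be chosen in terms of $S$ and $\varepsilon$. Decomposing further, we have $x_0\in(0,1)$ such that $3x_0\le y_0(c,K)$ and $|c_k|>2x_0$ for all $c\in F$ and $1\le k\le S$.

In the Collet–Eckmann case we also assume that Lemma 2.3(ii) holds on $F$, with a single $\kappa$, whenever $|c_{n'}|\le2x_0$. We then assume that $F$ has the property of Lemma 3.4 with a constant $\varepsilon'$ much smaller than $\kappa\varepsilon^2$.

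Below, $D,D',x,x'$ are integer powers of $2$. A record $n$ has *type* $(D,x)$ if $D\le D_n<2D$ and $x\le|c_n|<2x$. Since $D_n,D_{n+1}\ge1/S$, every type satisfies
$$D\ge1/(2S),\qquad x\ge1/(8SD).\tag{4.2}$$
For $x\le y\le x_0$, let $F(D,x,y)$ be the set of $c\in F$ having a record $n$ of type $(D,x)$ with $|c_j|\ge y$ for $1\le j<n$. Let $m(D,x)$ be the least number of sets of diameter at most $x/D$ covering $F(D,x):=F(D,x,x)$.

### Step 1. Nearby parameters have the same return

*Every subset $Z$ of $F(D,x,y)$ of diameter at most $y/D$ can be covered by $C_S$ sets of diameter at most $x/D$, where $C_S$ depends only on $S$.*

*Proof.* Cutting $Z$ into pieces, we may assume that its diameter is at most a small multiple of $y/D$, the multiple depending on $S$. Choose $c\in Z$ for which the record $n$ in question is least. Note that $n>S$.

By Lemma 2.1(i) and Koebe's theorem, $P_c^{n-1}$ is univalent on $B(c,y/(4D))$. So Corollary 3.2 applies on a disc containing $Z$. With (1.1), it gives for $\lambda,\lambda'\in Z$
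$$|\xi_n(\lambda)|\le3y,\qquad D_n(\lambda)\ge\frac D{2S^2},\qquad|\xi_n(\lambda)-\xi_n(\lambda')|\ge\frac D{2S}|\lambda-\lambda'|.$$
If the record $k$ of $\lambda$ were larger than $n$, Lemma 2.2(i) would give $D_k(\lambda)\ge(K-1)D_n(\lambda)\ge2D$, contrary to its type. Thus $k=n$ for all $\lambda\in Z$. Hence $|\xi_n|<2x$ on $Z$, and $\operatorname{diam}Z\le8Sx/D$. ∎

### Step 2. The recursion

We claim that for large $D$,
$$m(D,x)\le A_0D^{s+\varepsilon}+C'_S\sum_{D'\le2D/(K-1)}\ \sum_{x\le x'\le x_0}\Big(\frac D{D'}\Big)^{s+\varepsilon/2}m(D',x'),\tag{4.3}$$
where $A_0$ depends on $F$, but $C_S'$ depends only on $S$.

Put $x_*=x_0$ if $s=2$, and $x_*=\min(x_0,D^{-\varepsilon/4})$ otherwise. Classify $c\in F(D,x)$ by the type $(D',x')$ of the preceding record. Necessarily $x'\ge x$.

If $x'\ge x_*$, then $c\in F(D,x,\max(x,x_*))$. The whole of $F$ is covered by $O(D^{s+\varepsilon})$ sets of diameter $x_*/D$, using a grid or Lemma 3.4. Step 1 now gives the first term of (4.3).

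If $x'<x_*$, then $c\in F(D',x')\cap F(D,x,x')$, and $D'\le2D/(K-1)$ by Lemma 2.2(i). Take the $m(D',x')$ sets covering $F(D',x')$, cut each into pieces of diameter at most $x'/D$, and apply Step 1. When $s=2$, each set needs $O((D/D')^2)$ pieces. In the other case, Lemma 3.4 and (4.2) show that
$$O\big((D/D')^sD^{2\varepsilon'}\big)$$
pieces suffice. Here Lemma 2.3(ii) gives $D/D'\gtrsim x'^{-\kappa}\ge D^{\kappa\varepsilon/4}$. So for large $D$ the number of pieces is at most $(D/D')^{s+\varepsilon/2}$. This proves (4.3).

### Step 3. Conclusion

We show by induction on $D$ that, for some $A$,
$$m(D,x)\le AD^{s+\varepsilon}x^{-\varepsilon}.$$
By (4.2), bounded values of $D$ involve only finitely many types, and these are covered by taking $A$ large. For large $D$, insert the inductive bound in (4.3) and sum two geometric series. The second term is then at most
$$C(S,\varepsilon)K^{-\varepsilon/2}AD^{s+\varepsilon}x^{-\varepsilon}.$$
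Choosing $K$ with $C(S,\varepsilon)K^{-\varepsilon/2}\le1/2$, and $A\ge2A_0$, completes the induction.

By (4.1), each $c\in F$ lies in sets $F(D,x)$ with $x\le D^{-\tau}$ and $D$ arbitrarily large. By (4.2),
$$\sum_{D\ge2}\ \sum_{x\le D^{-\tau}}m(D,x)\Big(\frac xD\Big)^t\lesssim\sum_{D\ge2}D^{s+2\varepsilon-(1+\tau)t}\log D.$$
This converges for $t>(s+2\varepsilon)/(1+\tau)$. Hence $\operatorname{H-dim}E\le(s+2\varepsilon)/(1+\tau)$. Letting $\varepsilon\to0$ and $\tau\to\sigma$ proves Theorem 1. ∎

## §5. The construction of a Cantor set of parameters

We prove Theorem 2. The critical orbit will alternate between long free stays near a hyperbolic set and prescribed visits to $0$.

Fix $s<2$ with $s'(1+\sigma)<s$. Choose $\sigma_j\in(0,1)$ tending to $\sigma$, such that $s'(1+\sigma_j)<s$ and $1-\sigma_j$ is not a power of $2$. Write
$$1-\sigma_j=2^{-l_j}\alpha_j,\qquad l_j\in\{0,1,2,\dots\},\quad\tfrac12<\alpha_j<1.$$

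### Step 0. The hyperbolic set

Shishikura's construction [S, Corollary 3 and §§2, 6, 7] provides a parameter in $\partial M\cap U$, a simply connected domain, and $N\ge2$ inverse branches of iterates on this domain. Their images are disjoint and relatively compact in the domain, and their derivatives are at least $1/L$ in modulus, where $N>L^s$.

Shrinking the domain slightly and adjusting $L$, we obtain a parameter disc $B_0\subset U$ meeting $\partial M$, a Jordan domain $\Omega$, disjoint compact sets $Q_1,\dots,Q_N\subset\Omega$, and inverse branches
$$g_{e,\lambda}:\Omega\to Q_e,\qquad|g_{e,\lambda}'|\ge1/L,\qquad N\ge L^s.$$
They are holomorphic in $\lambda\in B_0$, and the corresponding orbit segments stay a definite distance from $0$. By Schwarz' lemma, their compositions contract exponentially.

By Montel's theorem there is $\lambda_0\in B_0$ whose critical orbit lands on the fixed point of $g_{1,\lambda_0}$. Then $\lambda_0\in\mathcal S$; put $\beta=\beta(\lambda_0)$. Some preimage of $0$ lies in $\Omega$, and $0$ is not periodic. So, after replacing $B_0$ by a small disc about $\lambda_0$, we also have inverse branches $h_\lambda:B(0,a)\to Q_0$, with $Q_0\subset\Omega$ compact. Put $Q=Q_0\cup\dots\cup Q_N$.

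### Step 1. Cells

A *cell of order $n$* is a holomorphic map $\varphi:\Omega\to B_0$ such that:

1. $\xi_n(\varphi(u))=u$, so that $\varphi$ is univalent;
2. for $\lambda=\varphi(u)$ there is a branch $H_\lambda$ of $P_\lambda^{-(n-1)}$ on $\Omega$, holomorphic in $\lambda$, with $H_\lambda(u)=\lambda$;
3. $|b_n-\beta|\le|\beta|/2$ on $\varphi(Q)$.

Put $D(\varphi)=1/|\varphi'(u_0)|$ for a fixed $u_0\in Q$. By (1.1) and Koebe's theorem, with constants common to all cells,
$$D_n(\lambda)\asymp|\varphi'(u)|^{-1}\asymp|H_\lambda'(u)|^{-1}\asymp D(\varphi)\qquad(\lambda\in\varphi(Q),\ u\in Q).\tag{5.1}$$

To find a first cell, let $z(\lambda)$ continue the preperiodic point $\lambda_0$ of $P_{\lambda_0}$. Differentiating along its orbit gives $1-z'(\lambda_0)=\beta\ne0$. Let $H_\lambda$ be $g_{1,\lambda}^k$ followed by the local inverse branch leading back to $z(\lambda)$. As $k\to\infty$, $H_\lambda(u)\to z(\lambda)$ uniformly. By Rouché's theorem, $\lambda=H_\lambda(u)$ has a unique solution $\varphi(u)$ near $\lambda_0$.

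For large $k$ this is a cell with $|b_n-\beta|\le|\beta|/4$ and with $D(\varphi)$ as large as we wish. We shall keep the sum of all later terms $1/D_i$ below $|\beta|/4$, which guarantees condition 3 throughout.

Given a cell $\varphi$ and a letter $e\in\{1,\dots,N\}$, the map $u\mapsto g_{e,\varphi(u)}(v)$ sends $\Omega$ into $Q_e$. It therefore has a unique fixed point $u(v)$, holomorphic in $v\in\Omega$. Then $v\mapsto\varphi(u(v))$ satisfies conditions 1 and 2, with inverse branch $H_\lambda\circ g_{e,\lambda}$. We call it a *child* of $\varphi$.

Along any sequence of children, the new terms $1/D_i$ have sum $O(1/D(\varphi))$. The image of the $e$-th child lies in $\varphi(Q_e)$, so
$$\text{different children of }\varphi\text{ are at distance}\gtrsim1/D(\varphi).\tag{5.2}$$

### Step 2. A visit to the critical point

Stage $j$ begins with finitely many cells. Let $\varphi_0$ be one of them, of order $n$. Take a word $e_1\dots e_m$, where $m=m_j$ is large, and let $\varphi_1,\dots,\varphi_m$ be the successive children, with inverse branches $H^i_\lambda$. Put
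$$D=D(\varphi_m),\qquad l=l_j,\qquad\alpha=\alpha_j,\qquad x=D^{-\sigma_j}.$$
In this step and the next, implicit constants may depend on $j$ and on the earlier stages, but not on $m$ or the word. Note that $D\to\infty$ with $m$.

Refine $\varphi_m$ as above, using $h_\lambda$ in place of $g_{e,\lambda}$. This gives a time $p$ and a univalent map $\psi:B(0,a)\to\varphi_m(Q_0)$ with $\xi_p(\psi(z))=z$. For $\lambda=\psi(z)$, the branch $G_\lambda=H_\lambda^m\circ h_\lambda$ of $P_\lambda^{-(p-1)}$ satisfies $G_\lambda(z)=\lambda$ and
$$|G_\lambda'(t)|\asymp1/D,\qquad|G_\lambda(t)-\lambda|\asymp|t-z|/D\qquad(|t|,|z|\le a/2).$$

The ratios $D(\varphi_{i+1})/D(\varphi_i)$ are bounded and $0<2-2\alpha<1$. So there is $i<m$ with $D(\varphi_i)\asymp D^{2-2\alpha}$. Choose a letter $e\ne e_{i+1}$, and put $A_\lambda=H^i_\lambda\circ g_{e,\lambda}$. Since $\lambda\in H_\lambda^i(Q_{e_{i+1}})$, Koebe's theorem gives
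$$|A_\lambda(u)-\lambda|\asymp D^{2\alpha-2}\quad(u\in\Omega),\qquad|A_\lambda'(u)|\asymp D^{2\alpha-2}\quad(u\in Q).$$

For $|z|<x\log D$, $\lambda=\psi(z)$ and $u\in\Omega$, define
$$t_0=\sqrt{A_\lambda(u)-\lambda},\qquad t_{k+1}=\sqrt{G_\lambda(t_k)-\lambda}\quad(0\le k<l).$$
Induction gives
$$|t_k|\asymp D^{2^{-k}\alpha-1},\qquad\text{and}\qquad|\partial t_k/\partial u|\asymp|t_k|\ \text{ for }u\in Q.$$
Indeed, for $k<l$ and large $D$ we have $2|z|\le|t_k|\le a/2$. So the radicands do not vanish, and the roots can be chosen holomorphically in $(z,u)$.

In particular $|t_l|\asymp x$. Thus $z\mapsto t_l(z,u)$ maps the disc $|z|<x\log D$ into a compact part of itself, and has a unique fixed point $z(u)$, holomorphic in $u$. Put $\varphi^*(u)=\psi(z(u))$.

For $\lambda=\varphi^*(u)$, the critical orbit visits $t_l,t_{l-1},\dots,t_0$ at the times $p,2p,\dots,(l+1)p$. It then passes through $A_\lambda(u)$ and reaches $u$ at a time $n^*\le(l+2)p+O(1)$. So $\varphi^*$ satisfies conditions 1 and 2, with inverse branch $G_\lambda\circ t_l$. On $\varphi^*(Q)$,
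$$D_{n^*}\asymp D/x=D^{1+\sigma_j}.\tag{5.3}$$

### Step 3. The critical orbit during the visit

Let $c\in\varphi^*(Q)$. For $1\le q\le l$, the points $c_{qp+1}$ and $c$ both lie in $G_c(B(0,a/2))$. For $q=l+1$, both lie in $H^i_c(Q)$. By Koebe's theorem, the derivatives along their two orbits are comparable at all times up to the end of that branch. Taking ratios of consecutive derivatives shows that, before the end, the distances to $0$ are comparable too. The last, boundedly many, steps follow $g_{e,c}$.

We have $D_{p+1}\asymp xD$. Each further block of length $p$ multiplies this by a factor $\asymp D|t_k|$, which is large. Also, $D_k\gtrsim1$ for $k\le p$, and $|c_k|\gtrsim1$ for $k<p$. Therefore:

- **(a)** $D_k\gtrsim D^{1-\sigma_j}$ for $p<k\le n^*$;
- **(b)** $|c_p|\asymp D^{-\sigma_j}$ and $D_p\asymp D$;
- **(c)** $|c_{qp}|\gtrsim D^{-\sigma_j}$ and $D_{qp}\gtrsim D$ for $2\le q\le l+1$;
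- **(d)** $|c_k|\gtrsim1$ at all other times $k\le n^*$.

Moreover, for large $m$ we have $p\le C\log D$, with $C$ independent of the stage.

By (a), the sum $\sum_{p<k\le n^*}1/D_k$ tends to $0$ as $m\to\infty$. By (5.3), so does the sum over the free part of the next stage. Choosing each $m_j$ large, we keep the total below $|\beta|/4$. Thus the maps $\varphi^*$ are cells, and they begin stage $j+1$.

### Step 4. The limit set

Let $Y$ consist of the points obtained by intersecting the nested compact sets $\varphi(Q)$ along infinite branches of this tree of cells. It is a Cantor set in $U$. For $c\in Y$, the critical orbit returns to $Q$ infinitely often and $\sum1/D_k<\infty$. So $Y\subset\mathcal S$.

During the free parts, the orbit stays a fixed distance from $0$. If the $m_j$ grow fast enough, (a)–(d) therefore give $\sigma(c)=\lim\sigma_j=\sigma$.

If $\sigma<1$, then $l_j$ is bounded and $1-\sigma_j$ is bounded below. For large $m_j$, (a) gives $D_k\ge e^{\chi k}$ for $p<k\le n^*$, with $\chi>0$ independent of $j$. The following free part is uniformly expanding. Hence $Y\subset\mathcal{CE}$.

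Let $\nu$ be the probability measure on $Y$ that divides the mass of a cell equally among its $N$ children, and passes the whole mass of $\varphi_m$ to $\varphi^*$. With constants depending on the stage,
$$\nu(\varphi^*)\le N^{-m}\le L^{-sm}\lesssim D^{-s}.$$
By (5.3) and $s'(1+\sigma_j)<s$, we can choose $m_j$ so large that $\nu(\varphi^*)\le D(\varphi^*)^{-s'}$. Passing through $i$ successive children divides the mass by $N^i\ge L^{is'}$, and multiplies $D(\varphi)$ by at most $CL^i$, by (5.1). Hence
$$\nu(\varphi)\le C\,D(\varphi)^{-s'}$$
for all cells in the tree, with a single constant $C$.

The measure $\nu$ has no atoms. If a Borel set $Z\subset Y$ has more than one point, let $\varphi$ be the last cell containing it. Then $Z$ meets two children of $\varphi$, so $\operatorname{diam}Z\gtrsim1/D(\varphi)$ by (5.2). Thus $\nu(Z)\le C'(\operatorname{diam}Z)^{s'}$. The mass distribution principle gives $\operatorname{H-dim}Y\ge s'$, which proves Theorem 2. ∎
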